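\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\upshape(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{teoA}{Theorem A}
\newtheorem*{coroB}{Corollary B}
\newtheorem*{teoC}{Theorem C}
\newtheorem*{teoD}{Theorem D}
\newtheorem*{question}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\wF}{\widetilde{\mathcal F}}
\newcommand{\wG}{\widetilde{\mathcal G}}
\newcommand{\mt}{\widetilde M}
\newcommand{\eps}{\varepsilon}

\title{Conservative intersections of transverse minimal foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the pairs of transverse minimal foliations that intersect in an Anosov foliation, in every closed $3$-manifold whose fundamental group is not virtually solvable. If one of the foliations is uniform, or if both are $\R$-covered, the intersection is Anosov exactly when it is conservative. It suffices, for instance, that it preserve a volume or that its closed leaves be dense. The main step holds for all Reebless pairs: if the intersection is conservative, then leaves in the universal cover meet in connected sets.

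\medskip
\noindent{\bf Keywords:} Transverse foliations, Anosov flows, slitherings, invariant measures.
\end{abstract}

\maketitle

\section{Introduction}

Two transverse foliations $\cF_1,\cF_2$ of a closed $3$-manifold $M$ meet in a one dimensional foliation $\cG$. The basic example is the pair of weak foliations of an Anosov flow. We call $\cG$ \emph{Anosov} if it is the orbit foliation of a topological Anosov flow. Fenley and Potrie \cite{FP1} raised the following problem.

\begin{question}
For minimal $\cF_1$ and $\cF_2$, which simple conditions force $\cG$ to be Anosov?
\end{question}

They solved it in the unit tangent bundle of a surface, where the only obstruction is a Reeb surface, as in an example of Matsumoto and Tsuboi \cite{MT}. Their proof starts from the fact that each minimal foliation of that manifold is already homeomorphic to a weak foliation of the geodesic flow.

Here we give an answer in terms of recurrence, and neither foliation is assumed to come from an Anosov flow. Say that $\cG$ is \emph{conservative} if every nonempty open set has positive measure for some transverse invariant measure of $\cG$. This holds if $\cG$ is the orbit foliation of a volume preserving flow. It also holds if the closed leaves of $\cG$ are dense.

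Recall that a foliation is \emph{$\R$-covered} if its leaf space in the universal cover $\mt$ is a line. It is \emph{uniform} if any two of its leaves in $\mt$ are at finite Hausdorff distance. Minimal uniform foliations are the ones given by Thurston's slitherings \cite{Thu}.

\begin{teoA}
Let $\cF_1,\cF_2$ be transverse minimal foliations of a closed $3$-manifold whose fundamental group is not virtually solvable. Assume that $\cF_1$ is uniform, or that both foliations are $\R$-covered. Then the following are equivalent:
\begin{enumerate}
\item $\cG$ is Anosov;
\item the closed leaves of $\cG$ are dense;
\item $\cG$ is conservative.
\end{enumerate}
When they hold, the flow is skew $\R$-covered and $\cF_1,\cF_2$ are its weak foliations.
\end{teoA}

In the uniform case nothing is asked of $\cF_2$ beyond minimality. Thus a minimal slithering that has a transverse minimal partner with conservative intersection must come from an Anosov flow. The example of \cite{MT} shows that conditions (i)--(iii) can fail.

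All minimal foliations of a Seifert manifold with hyperbolic base are uniform. This gives the following rigidity statement, in which no hyperbolicity is assumed.

\begin{coroB}
Let $M$ be a closed Seifert manifold with hyperbolic base orbifold. A nonsingular volume preserving flow on $M$ that is tangent to two transverse minimal foliations is, up to finite covers, orbit equivalent to the geodesic flow of a hyperbolic surface.
\end{coroB}

For arbitrary minimal foliations one more condition enters.

\begin{teoC}
Let $\cF_1,\cF_2$ be transverse minimal foliations of a closed $3$-manifold whose fundamental group is not virtually solvable. Then $\cG$ is Anosov if and only if both of the following hold:
\begin{enumerate}
\item $\cG$ is conservative;
\item in $\mt$, no leaf of one foliation meets two distinct non-separated leaves of the other.
\end{enumerate}
\end{teoC}

Both theorems rest on the next one. It needs neither minimality nor any hypothesis on the geometry of the leaves or on $\pi_1(M)$.

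\begin{teoD}
Let $\cF_1,\cF_2$ be transverse Reebless foliations of a closed $3$-manifold. If $\cG$ is conservative, then $L\cap E$ is connected for all leaves $L\in\wF_1$ and $E\in\wF_2$.
\end{teoD}

We do not classify the pairs that fail to be conservative, and we do not know whether (i) implies (ii) in Theorem C. Some hypothesis is needed even in hyperbolic manifolds. It is asked in \cite[\S1.2]{FP1} whether $\cG$ is always Anosov there, and \S\ref{s.example} gives a short example in which it is not.

\subsection{Outline of the strategy and organization of the paper}
The contradiction with conservativity always has the same form. We find transversals of a definite size that the holonomy of $\cG$ carries into sets of arbitrarily small measure. There are three steps.

\begin{itemize}
\item {\bf Escaping arcs} (\S\ref{s.escape}). Suppose that the leaves of $\wG$ through a quadrant return to a compact set, except for the leaf through the corner. Then the whole quadrant of definite size at a far point of that leaf comes from a tiny quadrant at its origin.
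\item {\bf Finding a corner} (\S\ref{s.connected}). If $L\cap E$ is disconnected, some leaf of $\wG$ links a loop that lies in the union of two leaves. An extremal leaf with this property is a corner as above. This proves Theorem D.
\item {\bf Uniform foliations} (\S\ref{s.uniform}). If $\cF_1$ is uniform, either the leaves of $\wF_2$ cross boundedly many periods of the slithering, and then $\cF_2$ is $\R$-covered, or a failure of condition (ii) produces escaping arcs.
\end{itemize}

Background is collected in \S\ref{s.pairs}. Theorems A and C and Corollary B are deduced in \S\ref{s.proofs}.

\subsection{Earlier work}
Barbot, Fenley and Potrie \cite{BaFP} extended the dichotomy of \cite{FP1} to uniformly equivalent $\R$-covered Anosov foliations. Fenley and Potrie \cite{FP2} treated the case in which $\wG$ has Hausdorff leaf space, and we use their theorem to conclude.

The closest work is \cite{FP3}. For foliations with Gromov hyperbolic leaves, it shows that $\cG$ is leafwise quasigeodesic unless it has a generalized Reeb surface or a lamination by bubble leaves. The idea of studying the region that two leaves enclose when their intersection is disconnected comes from \cite{BaFP,FP3}. A Reeb surface only produces wandering orbits inside one leaf, so its existence does not by itself contradict conservativity. Our argument produces an open set that all invariant measures ignore, and it does not use \cite{FP3}. The study of the interval of leaves met by a transverse leaf in \S\ref{s.uniform} is modeled on the description of $\R$-covered Anosov flows by Barbot \cite{Bar1} and Fenley \cite{Fen}.

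\section{Pairs of transverse foliations}\label{s.pairs}

The manifold $M$ is closed and connected. As in \cite{FP1}, foliations have $C^1$ leaves tangent to a continuous plane field. \emph{Reebless} means that there are no Reeb components and no sphere or projective plane leaves. Minimal foliations are Reebless.

For a Reebless foliation, $\mt$ is homeomorphic to $\R^3$. Each lifted leaf is a properly embedded plane with two \emph{sides}, and a curve transverse to the lifted foliation meets each leaf at most once \cite{Cal}.

Fix a transverse Reebless pair and orient $\wG$. We call its leaves \emph{orbits}. They are properly embedded lines, by the Poincar\'e--Bendixson theorem applied in a leaf of $\wF_1$. Arc length defines a continuous flow $\varphi_t$ on $\mt$ with these orbits.

\subsection{Boxes and rectangles}
A \emph{box} is a chart $[-1,1]^3\subset\mt$ with coordinates $(x,y,t)$ in which $\wF_1=\{x=\mathrm{const}\}$ and $\wF_2=\{y=\mathrm{const}\}$. A \emph{rectangle} is a compact surface transverse to $\wG$ with coordinates $(x,y)\in[0,1]^2$ that have the same property. A leaf of $\wF_1$ that meets a box or a rectangle determines $x$, and a leaf of $\wF_2$ determines $y$. Hence
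\begin{equation}\label{e.once}
\text{an orbit meets a box in at most one plaque, and a rectangle at most once.}
\end{equation}

A \emph{tube} around a compact orbit arc $\sigma$ is a thin flow box with core $\sigma$ whose two ends are rectangles. By \eqref{e.once}, an orbit crosses a tube at most once.

Two distinct leaves $E_1,E_2\in\wF_2$ are \emph{non-separated} if some sequence of leaves converges to both. In that case there is a family of leaves $E(s)$, $0<s\le\delta$, which fills a one-sided transversal at $E_1$ and also one at $E_2$, and converges to both as $s\to0$. Indeed, a leaf that crosses the first transversal between two terms of the sequence separates them, so it crosses the second transversal as well.

\subsection{Invariant measures}
A transverse invariant measure of $\cG$ assigns a locally finite measure to each transversal, compatibly with holonomy. We lift such measures to $\mt$. To show that $\cG$ is not conservative, it is enough to find one nonempty open subset of a transversal on which they all vanish. A closed leaf defines an invariant measure by counting intersections. So $\cG$ is conservative if its closed leaves are dense.

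\subsection{The Hausdorff case}
We use the following result of Fenley--Potrie and Barthelm\'e--Fenley--Potrie.

\begin{theorem}\label{t.hausdorff}
Let $\cF_1,\cF_2$ be transverse minimal foliations of $M$, with $\pi_1(M)$ not virtually solvable. Suppose that the restriction of $\wG$ to each leaf of $\wF_1$ and of $\wF_2$ has Hausdorff leaf space. Then $\cG$ is the orbit foliation of a topological Anosov flow with weak foliations $\cF_1$ and $\cF_2$.
\end{theorem}

Here the leaves are Gromov hyperbolic because the foliations are minimal and $\pi_1(M)$ has exponential growth (see \cite[\S2.3]{FP1}). The main theorem of \cite{FP2} then says that $\cG$ is leafwise quasigeodesic. For minimal foliations this gives the conclusion, by \cite[\S\S5--6]{BFP}; compare \cite[\S6]{FP1}.

The flow in Theorem \ref{t.hausdorff} is transitive, since a proper attractor would be a closed union of weak unstable leaves. Its closed orbits are therefore dense \cite{BM}.

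\section{Escaping arcs}\label{s.escape}

\begin{lemma}\label{l.escape}
Let $Q=[0,1]^2$ be a rectangle and let $o=(0,0)$. Let $Z$ be either $\{o\}$ or the side $[0,1]\times\{0\}$. Suppose that there is a continuous function $T:Q\setminus Z\to(0,\infty)$ such that
\begin{enumerate}
\item $T(z)\to\infty$ as $z\to o$;
\item the points $\varphi_{T(z)}(z)$ lie in a compact set $K$.
\end{enumerate}
If $Z$ is a side, suppose also that every point of $\mt$ is the center of a box none of whose deck translates meets both leaves of $\wF_1$ through $(0,0)$ and $(1,0)$. Then $\cG$ is not conservative.
\end{lemma}

\begin{proof}
Write $a_z=\varphi_{[0,T(z)]}(z)$. Let $L\in\wF_1$ and $E\in\wF_2$ be the leaves through $o$.

Choose times $t_n\to\infty$ and deck transformations $g_n$ such that $g_n\varphi_{t_n}(o)$ converges to a point $p$. Take a box centered at $p$, as in the last hypothesis when that applies. Let $S=(-1,1)^2\times\{0\}$ be its central transversal, and put $S_n=g_n^{-1}S$, with the induced coordinates. For large $n$, the forward ray of $o$ crosses $S_n$ at a point $q_n=(x_n,y_n)$, and $(x_n,y_n)\to(0,0)$. The sets $S_n$ leave every compact set, because the ray is proper.

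Holonomy along the ray sends the germ of $Q$ at $o$ to one of the four quadrants at $q_n$. After passing to a subsequence and changing signs of coordinates, this quadrant is the closure of
\[
U_n=\{(x,y)\in S_n:\ x>x_n,\ y>y_n\}.
\]
For large $n$ we have $U_n\supset g_n^{-1}U$, where $U=(\frac12,1)^2\subset S$.

For $0<\delta<1$, put $N_\delta=(0,\delta)^2$ if $Z=\{o\}$, and $N_\delta=(0,1)\times(0,\delta)$ otherwise. We claim that, for large $n$, every point of $U_n$ lies on an arc $a_z$ with $z\in N_\delta$.

Let $C$ be the union of the arcs $a_z$ with $\max(x(z),y(z))\ge\delta$ if $Z=\{o\}$, and with $y(z)\ge\delta$ otherwise. It is compact, since $T$ is continuous. Take $n$ so large that $S_n$ misses $C\cup K\cup Q$, and define
\[
Y=\{w\in U_n:\ w\in a_z\text{ for some }z\in Q\setminus Z\}.
\]
If $w\in Y$ lies on $a_z$, then $z\in N_\delta$. Indeed, $w\notin L\cup E$, so both coordinates of $z$ are positive, and $w\notin C$. When $Z$ is a side we also have $x(z)\ne1$, because $S_n$ meets $L$. It remains to prove that $Y=U_n$.

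\emph{$Y$ is nonempty.} An interior point $z$ of $Q$ close to $o$ reaches $U_n$ in a bounded time. By (i), this time is less than $T(z)$.

\emph{$Y$ is open.} Let $w\in Y$ lie on $a_z$. The point $z$ is interior to $Q$, and $w$ is not an endpoint of $a_z$. Since $T$ is continuous, points of $U_n$ near $w$ lie on arcs $a_{z'}$ with $z'$ near $z$.

\emph{$Y$ is closed in $U_n$.} Let $w_k\in a_{z_k}$ converge to $w\in U_n$, and assume that $z_k\to z$. Suppose that $y(z)=0$. Then the leaves of $\wF_2$ through $z_k$ meet the side $\{0\}\times[0,1]$ at points tending to $o$. By holonomy along the ray of $o$, they meet $S_n$ in segments tending to $\{y=y_n\}$. This contradicts $w\in U_n$. Hence $z\notin Z$, so $T(z_k)\to T(z)$ and $w\in a_z$.

As $U_n$ is connected, the claim follows. The resulting map $U_n\to N_\delta$ is locally a holonomy map, and it is injective by \eqref{e.once}. Every transverse invariant measure $\mu$ therefore satisfies
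\[
\mu(U)\le\mu(U_n)\le\mu(N_\delta).
\]
The sets $N_\delta$ have finite measure and decrease to the empty set as $\delta\to0$. Thus $\mu(U)=0$.
\end{proof}

\section{Connected intersections}\label{s.connected}

We now prove Theorem D. Suppose that $L\in\wF_1$ and $E\in\wF_2$ have disconnected intersection. We will construct the data of Lemma \ref{l.escape} with $Z=\{o\}$.

\subsection{An orbit that links a loop}
An orbit is a proper line in $\mt\cong\R^3$. It therefore has a linking number with any loop disjoint from it, namely its algebraic intersection with a $2$-chain bounded by the loop.

\begin{lemma}\label{l.link}
Let $c$ be a component of $L\cap E$. There are leaves $L_0\ne L$ of $\wF_1$ and $E_0\ne E$ of $\wF_2$, and a loop $\ell\subset L_0\cup E_0$, such that $c$ has nonzero linking number with $\ell$.
\end{lemma}

\begin{proof}
Take $p\in c$ and a point $q$ in another component of $L\cap E$. Join $p$ to $q$ by arcs $\alpha\subset L$ and $\beta\subset E$ that meet $c$ only at $p$. We may choose a box centered at $p$ in which $\alpha$ starts along the positive $y$-axis and $\beta$ starts along the positive $x$-axis.

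For small $(a,b)$, lift $\alpha$ to the leaf of $\wF_1$ through $\{x=a\}$, and lift $\beta$ to the leaf of $\wF_2$ through $\{y=b\}$. Let both lifts start at $(a,b,0)$, run parallel to the axes inside the box, and end at a common point near $q$. They form a loop $\ell_{a,b}$ that depends continuously on $(a,b)$. Away from a neighborhood of $p$, this loop stays disjoint from $c$.

Fix a small $\eps>0$, put $b=-\eps$, and let $a$ run from $-\eps$ to $\eps$. The lift of $\beta$ never meets $c$. The lift of $\alpha$ sweeps across $c$ exactly once, transversely. So the linking numbers of $c$ with $\ell_{-\eps,-\eps}$ and $\ell_{\eps,-\eps}$ differ by one, and one of them is nonzero.
\end{proof}

For a leaf $L'\ne L_0$ of $\wF_1$, let $H(L')$ be the closure of the side of $L'$ that does not contain $L_0$. Define $H(E')$ in the same way for leaves $E'\ne E_0$ of $\wF_2$. If $L''\subset H(L')$, then $H(L'')\subset H(L')$, and likewise for $\wF_2$. The set
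\[
A=H(L)\cap H(E)
\]
is closed, is a union of orbits, contains $c$, and is disjoint from $\ell$.

Perturb $\ell$ in the complement of $A$ to a smooth embedded loop, and take a Seifert surface for it. Collapsing a collar of this surface gives a continuous map $\theta:A\to\R/\Z$ that vanishes outside a compact set $K\subset\mt$. The linking number of an orbit $c'\subset A$ with $\ell$ is the net variation $I(c')\in\Z$ of $\theta$ along $c'$. For $z\in A\setminus K$, let $I^+(z)$ and $I^-(z)$ be the variations along the parts of its orbit after and before $z$. These are integers too.

The function $I$ is not continuous, because orbits can break in the limit. It is, however, additive. Call an orbit a \emph{limit} of orbits $c_n$ if it contains the limit of a sequence of points $p_n\in c_n$.

\begin{lemma}\label{l.additive}
Let $c_n\subset A$ be orbits. After passing to a subsequence, there are finitely many limits $e_j\subset A$ of $(c_n)$ such that $I(c_n)=\sum_jI(e_j)$ for large $n$.

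If moreover $z_n\in c_n$ converges to $z\notin K$, then along a further subsequence each of $I^\pm(z_n)-I^\pm(z)$ is a sum of numbers $I(e_j)$.
\end{lemma}

\begin{proof}
Cover $K$ by the interiors of finitely many boxes. By \eqref{e.once} we may assume that, in each box, the plaque of $c_n$ either converges or is absent for all $n$. Then the accumulation points of $(c_n)$ in $K$ lie on finitely many limits $e_j$.

Choose a compact arc $\sigma_j\subset e_j$ whose interior contains $e_j\cap K$. Take disjoint tubes around these arcs, with ends outside $K$. For large $n$, the orbit $c_n$ crosses each tube exactly once, close to its core, and meets $K$ nowhere else. The variation of $\theta$ along such a crossing is an integer close to $I(e_j)$, so it equals $I(e_j)$.

For the second statement, include the orbit of $z$ among the $e_j$, with $z$ in the interior of its arc. Each of the other tubes is crossed either before or after $z_n$. Pass to a subsequence on which these choices are constant.
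\end{proof}

\subsection{An extremal orbit}
\begin{lemma}\label{l.extremal}
There are leaves $L_*\in\wF_1$ and $E_*\in\wF_2$, and an orbit $c_*\subset L_*\cap E_*\cap A$, such that $I(c_*)\ne0$ and such that $I$ vanishes on every orbit in
\[
A_*=H(L_*)\cap H(E_*)\subset A
\]
that is not contained in $L_*\cap E_*$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of orbits in $A$ with $I\ne0$. It contains $c$. Consider the sets $H(L')$, for leaves $L'$ that contain an orbit of $\Sigma$, ordered by inclusion.

Every chain has a lower bound. To see this, use second countability to choose a decreasing sequence $H(L_n)$ in the chain with the same intersection as the chain. Take $c_n\in\Sigma$ contained in $L_n$. By Lemma \ref{l.additive}, some limit $e$ of a subsequence belongs to $\Sigma$. It lies in every closed set $H(L_n)$, so its leaf gives a lower bound.

By Zorn's lemma there is a minimal element $H(L_*)$. No orbit of $\Sigma$ lies in its interior.

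Repeat the argument with the sets $H(E')$, using only the orbits of $\Sigma$ that lie in $L_*$. Limits of such orbits stay in $L_*$. We obtain a leaf $E_*$ and an orbit $c_*\in\Sigma$ in $L_*\cap E_*$ such that no orbit of $\Sigma$ in $L_*$ lies in the interior of $H(E_*)$. These leaves have the required property.
\end{proof}

Let $\sigma\subset c_*$ be a compact arc whose interior contains $c_*\cap K$, and let $o$ be its last point. Take a tube $N_0$ around $\sigma$ with ends outside $K$. In its exit end, take a small rectangle $Q\subset A_*$ with corner $o=(0,0)$, so that $\{x=0\}\subset L_*$ and $\{y=0\}\subset E_*$.

For $z\in Q$, let $c_z$ be the orbit of $z$, and let $z^-$ be the point at which $c_z$ enters $N_0$. If $Q$ is small, the variation of $\theta$ from $z^-$ to $z$ is $I(c_*)$. Since $I(c_z)=0$ for $z\ne o$, we get
\begin{equation}\label{e.balance}
I^-(z^-)+I^+(z)=-I(c_*)\ne0\qquad\text{for } z\in Q\setminus\{o\}.
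\end{equation}

Both terms on the left are locally constant on $Q\setminus\{o\}$. Indeed, let $z_n\to z\ne o$, and suppose for instance that $x(z)>0$. Then, for large $n$, the orbits $c_{z_n}$ lie in a fixed set $H(L')$ disjoint from $L_*$. All limits of their subsequences therefore lie in $A_*\setminus L_*$ and have $I=0$. Lemma \ref{l.additive} gives the assertion.

The set $Q\setminus\{o\}$ is connected, so both terms in \eqref{e.balance} are constant, and one of them is nonzero. Reversing the flow and exchanging the ends of $N_0$ if necessary, we may assume that $I^+\ne0$. In particular,
\begin{equation}\label{e.return}
\text{the forward ray of every $z\in Q\setminus\{o\}$ meets $K$.}
\end{equation}

\subsection{A continuous return time}
First we observe that \emph{in any box, at most one plaque is accumulated by the orbits $c_z$ as $z\to o$.} Suppose that $c_{z_n}$ and $c_{z'_n}$ accumulate on two plaques with different $x$-coordinates, where $z_n,z'_n\to o$. Any leaf of $\wF_1$ that passes strictly between these plaques separates $z_n$ from $z'_n$ for large $n$. It thus meets arbitrarily small neighborhoods of $o$ in $Q$, and so it contains $o$. This cannot hold for infinitely many leaves. The same argument applies to the $y$-coordinate.

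It follows that the points of $K$ accumulated by $c_z$ as $z\to o$ lie on $c_*$ and on finitely many other orbits $e_1,\dots,e_m$. For each $j$, take a tube $N_j$ around an arc of $e_j$ whose interior contains $e_j\cap K$. Choose these tubes disjoint from each other and from $c_*$. After making $N_0$ thinner, they are also disjoint from $N_0$. Let $D_j$ be the entrance end of $N_j$, which we take small enough to lie in a box.

By the observation, we can shrink $Q$ so that, for every $z\in Q$:
\begin{itemize}
\item $c_z\cap K$ is contained in $N_0\cup\dots\cup N_m$;
\item $c_z$ does not meet the boundary of any $D_j$.
\end{itemize}

Let $z\in Q\setminus\{o\}$. Its forward ray does not cross $N_0$ again. By \eqref{e.return}, it therefore meets $D=D_1\cup\dots\cup D_m$. Let $T(z)$ be the first time at which it does so.

The function $T$ is lower semicontinuous because $D$ is closed. It is upper semicontinuous because the ray crosses $D$ transversely at an interior point. Finally, $T(z)\to\infty$ as $z\to o$, since $c_*$ misses $D$. Lemma \ref{l.escape} applies, so $\cG$ is not conservative. This proves Theorem D. \qed

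\section{Uniform foliations}\label{s.uniform}

\begin{prop}\label{p.uniform}
Let $\cF_1,\cF_2$ be transverse minimal foliations, with $\cF_1$ uniform and $\cG$ conservative. Then no leaf of $\wF_1$ meets two distinct non-separated leaves of $\wF_2$.
\end{prop}

We may pass to a double cover in which $\cF_1$ is co-oriented. Conservativity lifts to this cover. So does minimality: a minimal set upstairs projects onto $M$, and the connected cover cannot be the disjoint union of that set and its deck image.

A uniform Reebless foliation is $\R$-covered \cite{FP4}. If it is also minimal and co-oriented, the action of $\pi_1(M)$ on its leaf space commutes with a homeomorphism that has no fixed points \cite{Thu}; see also \cite[Chapter 9]{Cal}. We can thus parametrize the leaves of $\wF_1$ by a continuous function
\[
h:\mt\to\R
\]
so that deck transformations act on $\R$ by increasing homeomorphisms commuting with $s\mapsto s+1$. The sets $\{h>s\}$ and $\{h<s\}$ are connected. Having $h$-oscillation at most a given integer is a property invariant under deck transformations.

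\begin{lemma}\label{l.trichotomy}
Either $h$ is unbounded above on every leaf of $\wF_2$, or it is unbounded below on every leaf of $\wF_2$, or $\cF_2$ is $\R$-covered.
\end{lemma}

\begin{proof}
Consider the set of leaves of $\wF_2$ on which $h$ is unbounded above. It is invariant under deck transformations. A leaf that separates two of its members belongs to it, because each set $\{h>s\}$ is connected. If it is nonempty, then by minimality two of its members cross a common transversal. It then contains an interval of leaves, and by minimality again it contains all leaves. The same holds with ``below'' in place of ``above''.

So we may assume that $h$ is bounded on every leaf of $\wF_2$. For an integer $k$, the union of the leaves on which $h$ has oscillation at most $k$ is closed and invariant. It is nonempty for some $k$, and for that $k$ it is all of $\mt$.

For each leaf $E$ and large $n$, each of the connected sets $\{h>n\}$ and $\{h<-n\}$ lies on one side of $E$. Call a side \emph{bounded} if it contains neither. A bounded side misses $\{h>\sup_Eh\}$ and $\{h<\inf_Eh\}$, so $h$ has oscillation at most $k$ on it. A leaf has at most one bounded side.

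We claim that there are no bounded sides. Otherwise their union is nonempty, open, saturated and invariant, so it is all of $\mt$. Two bounded sides that intersect are nested: the leaves that bound them are disjoint or equal, and their complements intersect, since both contain $\{h>n\}$ for large $n$. Hence lying in a common bounded side is an equivalence relation with open classes. There is only one class, so $h$ has oscillation at most $k$ on $\mt$. This is absurd, and the claim follows.

Thus every leaf has $\{h>n\}$ on one side and $\{h<-n\}$ on the other, for large $n$. Suppose that $E_1,E_2$ are distinct and non-separated. Let $V_i$ be the side of $E_i$ that does not contain the other leaf. The sets $V_1,V_2$ are disjoint, so one contains $\{h>n\}$ and the other contains $\{h<-n\}$.

For small $s$, the leaf $E(s)$ of \S\ref{s.pairs} misses $V_1\cup V_2$. It does not separate $E_1$ from $E_2$, because both lie on the same side as the leaves $E(s')$ with $s'<s$. So $V_1$ and $V_2$ lie on one side of $E(s)$, and its other side is bounded. This contradicts the claim. Hence the leaf space of $\wF_2$ is Hausdorff.
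\end{proof}

\begin{proof}[Proof of Proposition \ref{p.uniform}]
Suppose that $E_1,E_2\in\wF_2$ are distinct and non-separated. By Lemma \ref{l.trichotomy}, the intervals $h(E_1)$ and $h(E_2)$ are unbounded on the same side. So they both contain some interval $J=[r,r+1]$.

By Theorem D, the function $h$ identifies the space of orbits in $E_i$ with the interval $h(E_i)$. There is therefore a compact arc in $E_i$, transverse to $\wG$, that $h$ maps homeomorphically onto $J$. Thicken it along the leaves of $\wF_1$, toward the leaves $E(s)$. For small $\delta$ this gives disjoint rectangles $Q_1,Q_2$, each with coordinates $(u,s)\in J\times[0,\delta]$. The point $(u,s)$ of $Q_i$ lies in $\{h=u\}\cap E(s)$ if $s>0$, and in $\{h=u\}\cap E_i$ if $s=0$.

Let $Z\subset Q_1$ be the side $\{s=0\}$. By Theorem D, each $z\in Q_1\setminus Z$ lies on the same orbit as the point of $Q_2$ with the same coordinates. Let $T(z)\ne0$ be the flow time from the first point to the second. It is continuous, because holonomy along this arc preserves both coordinates. So it has constant sign, and we may take it positive. Moreover $T(z)\to\infty$ as $z\to(r,0)$, since an orbit in $E_1$ cannot reach $E_2$.

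Every point of $\mt$ is the center of a box on which $h$ has oscillation less than $1$. The deck translates of this box have the same property, so none of them meets both $\{h=r\}$ and $\{h=r+1\}$. Lemma \ref{l.escape} now shows that $\cG$ is not conservative, a contradiction.
\end{proof}

\section{Proofs of the main results}\label{s.proofs}

\begin{proof}[Proof of Theorem C]
Assume (i) and (ii). Suppose that two distinct orbits $c_1,c_2$ in a leaf $L\in\wF_1$ are non-separated in $L$. The leaves of $\wF_2$ that contain them are then equal or non-separated. The first case is excluded by Theorem D and the second by (ii). The same argument applies in the leaves of $\wF_2$. So Theorem \ref{t.hausdorff} shows that $\cG$ is Anosov.

Conversely, let $\cG$ be Anosov. Its orbit space in $\mt$ is a plane \cite{Bar1,Fen,BM}, so the space of orbits in each leaf is Hausdorff. By Theorem \ref{t.hausdorff} and the remark after it, closed leaves are dense. This gives (i).

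Now suppose that a leaf of one foliation meets two distinct leaves of the other. The space of orbits in the first leaf is a line, so the other two leaves are joined by a transversal. The leaves through its interior separate them. This gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem A]
We have just seen that (i) implies (ii), and (ii) implies (iii) by \S\ref{s.pairs}. Assume (iii).

If both foliations are $\R$-covered, condition (ii) of Theorem C is vacuous. If $\cF_1$ is uniform, then $\wF_1$ has no non-separated leaves, and Proposition \ref{p.uniform} gives the rest of that condition. In both cases $\cG$ is Anosov, with weak foliations $\cF_1$ and $\cF_2$.

An Anosov flow with an $\R$-covered weak foliation is either skew or orbit equivalent to a suspension \cite{Bar1,Fen}. A suspension has virtually solvable fundamental group, so the flow is skew.
\end{proof}

\begin{proof}[Proof of Corollary B]
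The group $\pi_1(M)$ is not virtually solvable. By \cite{Bri}, a minimal foliation of $M$ is isotopic to one transverse to the fibers; see \cite[\S2.2]{FP1}. Such a foliation is uniform. By Theorem A, the flow is orbit equivalent to a transitive topological Anosov flow, and hence to a smooth one \cite{Sha}. The classification of Anosov flows on Seifert manifolds \cite{Ghy,Bar2} completes the proof.
\end{proof}

\section{An example in hyperbolic manifolds}\label{s.example}

There are closed hyperbolic $3$-manifolds with Anosov flows that are not $\R$-covered \cite{BI}. After passing to a finite cover, their weak foliations are co-orientable. The next proposition applies to these flows. A topological form of the pair that it constructs is implicit in the model for Anosov flows given in \cite{BFM}.

\begin{prop}
Let $\cF$ be the weak unstable foliation of a smooth transitive Anosov flow. Suppose that $\cF$ is co-orientable and not $\R$-covered. Then $\cF$ is transverse to an isotopic copy $\cF'$ of itself, and this pair of minimal foliations violates condition {\upshape(ii)} of Theorem C. In particular, $\cF\cap\cF'$ is not Anosov.
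\end{prop}

\begin{proof}
Let $X$ generate the flow. The plane field $T\cF$ is $C^1$ \cite{HP}. By averaging along the flow, we find a $C^1$ form $\alpha$ that defines $\cF$ and satisfies $\iota_Xd\alpha=-\rho\,\alpha$ with $\rho>0$. Let $\psi_t$ be the flow of a $C^1$ vector field $Y$ with $\alpha(Y)=1$. Then, uniformly on $M$,
\[
(\psi_t^*\alpha)(X)=t\,d\alpha(Y,X)+o(t)=t\rho+o(t).
\]
So for small $t>0$ the foliation $\cF'=\psi_{-t}(\cF)$ is transverse to $X$, and hence to $\cF$. We take $t$ small compared with the size of the local product structure of the flow.

Let $L_1,L_2$ be distinct non-separated leaves of $\wF$. Choose the sign of $\alpha$ so that the leaves converging to both lie on their negative sides. Fix points $p_i\in L_i$. One such leaf $L$ contains points $\psi_{-s_i}(p_i)$ with $0<s_i<t$, for $i=1,2$.

Move $p_i$ backward along its $X$-orbit. The number $s_i$ varies continuously. It eventually reaches $t$, because the strong stable segment from $p_i$ to $L$ is expanded. So $L$ meets both $\psi_{-t}(L_1)$ and $\psi_{-t}(L_2)$, which are non-separated leaves of the lift of $\cF'$.
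\end{proof}

We do not know a conservative pair that violates condition (ii). This leaves the following question.

\begin{question}
Is every conservative intersection of two transverse minimal foliations of a closed hyperbolic $3$-manifold Anosov? In Theorem A, can conservativity be replaced by the existence of a dense leaf of $\cG$?
\end{question}

\begin{thebibliography}{BaFP}
\bibitem[Bar1]{Bar1} T. Barbot, Caract\'erisation des flots d'Anosov en dimension 3 par leurs feuilletages faibles, \emph{Ergodic Theory Dynam. Systems} 15 (1995).
\bibitem[Bar2]{Bar2} T. Barbot, Flots d'Anosov sur les vari\'et\'es graph\'ees au sens de Waldhausen, \emph{Ann. Inst. Fourier} 46 (1996).
\bibitem[BaFP]{BaFP} T. Barbot, S. Fenley, R. Potrie, On transverse $\R$-covered minimal foliations, preprint.
\bibitem[BFM]{BFM} T. Barthelm\'e, S. Fenley, K. Mann, Reconstructing flows from the orbit space, arXiv:2509.01594.
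\bibitem[BFP]{BFP} T. Barthelm\'e, S. Fenley, R. Potrie, Collapsed Anosov flows and self orbit equivalences, \emph{Comment. Math. Helv.} 98 (2023).
\bibitem[BM]{BM} T. Barthelm\'e, K. Mann, \emph{Pseudo-Anosov flows: a plane approach}, monograph.
\bibitem[BI]{BI} C. Bonatti, I. Iakovoglou, Anosov flows on 3-manifolds: the surgeries and the foliations, \emph{Ergodic Theory Dynam. Systems} 43 (2023).
\bibitem[Bri]{Bri} M. Brittenham, Essential laminations in Seifert-fibered spaces, \emph{Topology} 32 (1993).
\bibitem[Cal]{Cal} D. Calegari, \emph{Foliations and the geometry of 3-manifolds}, Oxford University Press, 2007.
\bibitem[Fen]{Fen} S. Fenley, Anosov flows in 3-manifolds, \emph{Ann. of Math.} 139 (1994).
\bibitem[FP1]{FP1} S. Fenley, R. Potrie, Transverse minimal foliations on unit tangent bundles and applications, arXiv:2303.14525.
\bibitem[FP2]{FP2} S. Fenley, R. Potrie, Intersection of transverse foliations in 3-manifolds: Hausdorff leafspace implies leafwise quasi-geodesic, arXiv:2310.05176.
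\bibitem[FP3]{FP3} S. Fenley, R. Potrie, Partially hyperbolic diffeomorphisms, ergodicity, and transverse foliations in dimension 3, arXiv:2510.15176.
\bibitem[FP4]{FP4} S. Fenley, R. Potrie, Minimality of the action on the universal circle of uniform foliations, \emph{Groups Geom. Dyn.} 15 (2021).
\bibitem[Ghy]{Ghy} \'E. Ghys, Flots d'Anosov sur les 3-vari\'et\'es fibr\'ees en cercles, \emph{Ergodic Theory Dynam. Systems} 4 (1984).
\bibitem[HP]{HP} M. Hirsch, C. Pugh, Stable manifolds and hyperbolic sets, \emph{Proc. Sympos. Pure Math.} 14 (1970).
\bibitem[MT]{MT} S. Matsumoto, T. Tsuboi, Transverse intersections of foliations in three-manifolds, \emph{Monogr. Enseign. Math.} 38 (2001).
\bibitem[Sha]{Sha} M. Shannon, \emph{Dehn surgeries and smooth structures on 3-dimensional transitive Anosov flows}, thesis, Universit\'e de Bourgogne, 2020.
\bibitem[Thu]{Thu} W. Thurston, Three-manifolds, foliations and circles, I, arXiv:math/9712268.
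\end{thebibliography}

\end{document}
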